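# Dirichlet–Ferguson measures as limits of random stirring and of split–merge dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interchange model with weight $\beta>0$ per cycle, on expanders of arbitrary degree and on hypercubes. We show that, at every time, all long cycles are macroscopic and their normalized lengths follow the Poisson–Dirichlet law $\mathrm{PD}(\beta)$. Random colorings of the cycles thus converge to Dirichlet–Ferguson measures. In particular, random stirring on the hypercube has macroscopic cycles exactly above the percolation threshold. We also show that, for every $\beta>0$, $\mathrm{PD}(\beta)$ is the only invariant law of the split–merge process.

## 1. Introduction and main results

Fix $\beta>0$ and a probability measure $\sigma$ on a locally compact Polish space $X$. The *Dirichlet–Ferguson measure* $\mathcal D_{\beta\sigma}$ is the law of $\sum_i p_i\delta_{Y_i}$, where $(p_i)_i$ has the Poisson–Dirichlet law $\mathrm{PD}(\beta)$ and the $Y_i$ are independent samples from $\sigma$. In computing its characteristic functional, Dello Schiavo [3, §3.2] showed that, for $f\in\mathcal C_c(X)$,

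$$\int(\eta f)^r\,d\mathcal D_{\beta\sigma}(\eta)=\frac{r!}{\langle\beta\rangle_r}\,Z_r(\beta\sigma f,\dots,\beta\sigma f^r).\tag{1.1}$$

Here $\langle\beta\rangle_r$ is the rising factorial and $Z_r$ is the cycle index of the symmetric group.

The right-hand side describes a permutation which is uniform except for a weight $\beta$ per cycle, and whose cycles are colored independently according to $\sigma$. We address two questions about how canonical this makes $\mathcal D_{\beta\sigma}$. Does it still appear when the permutation is built from local transpositions, and is far from uniform? Is it singled out by its invariance under a natural dynamics?

**Random stirring.** Let $G=(V,E)$ be a $D$-regular graph on $n$ vertices and fix $T>0$. A *link* is a point of $E\times[0,T]$. A finite set $\omega$ of links defines a permutation $\pi_\omega$ of $V$, obtained by applying the corresponding transpositions in chronological order. Let $\ell(\omega)$ be its number of cycles. The *interchange model* is the law $\mathbb P$ with density proportional to $\beta^{\ell(\omega)}$ with respect to the Poisson process of rate $1/D$ on each edge. The case $\beta=1$ is random stirring. The case $\beta=2$ is Tóth's representation [19] of the quantum Heisenberg ferromagnet.

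Goldschmidt, Ueltschi and Windridge [8] conjectured that the macroscopic cycles of such models follow $\mathrm{PD}(\beta)$, whatever the local geometry. We prove this for two families of graphs. *Expanders* are sequences of regular graphs, of bounded or unbounded degree, whose simple random walks have second eigenvalue at most $1-\gamma$ for a fixed $\gamma>0$. They include complete graphs, Hamming graphs of fixed dimension, and typical random regular graphs of degree at least three. *Hypercubes* are the graphs $\{0,1\}^D$.

Let $C_z$ be the cycle of $z$. Let $p^n$ list the cycle lengths, divided by $n$, in decreasing order. It belongs to the space $\nabla:=\{p_1\ge p_2\ge\dots\ge0,\ \sum_ip_i\le1\}$, which is compact in the product topology. Let $\zeta(s)$ be the survival probability of a Poisson$(s)$ branching process, and set $\bar\beta:=\max(\beta,1/\beta)$.

**Theorem 1.1** (see §3). *Consider expanders or hypercubes with $n\to\infty$, and let $\beta,T>0$ be arbitrary.*

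*(i) Long cycles are macroscopic:*
$$\lim_{L\to\infty,\ \delta\to0}\ \limsup_n\ \tfrac1n\,\mathbb E\,\#\{z: L<|C_z|\le\delta n\}=0.$$

*(ii) Let $p^n\to p$ in law along a subsequence, and set $m:=\sum_ip_i$. Conditionally on $m>0$, the partition $p/m$ has law $\mathrm{PD}(\beta)$ and is independent of $m$. If the cycles receive independent $\sigma$-distributed colors, the empirical measure of the vertex colors converges in law to*
$$m\,\eta+(1-m)\,\sigma,\qquad \eta\sim\mathcal D_{\beta\sigma}\ \text{ independent of } m.$$

*(iii) If $D\to\infty$, then $\zeta(T/\bar\beta)\le m\le\zeta(\bar\beta T)$ almost surely. In particular, for $\beta=1$ the whole sequence $p^n$ converges in law to $\zeta(T)$ times a $\mathrm{PD}(1)$ partition.*

For $\beta=1$ on the complete graph, this is a theorem of Schramm [18]. For integer $\beta\ge2$ on the complete graph, Björnberg, Fröhlich and Ueltschi [2] verified the prediction for the generating functions accessible through quantum spins. Macroscopic cycles, without their joint law, were obtained on two-dimensional Hamming graphs in [1] and on random regular graphs in [17]. On the hypercube, Kotecký, Miłoś and Ueltschi [11] found cycles of length $n^a$, $a<1/2$, at large times, and conjectured macroscopic cycles with Poisson–Dirichlet statistics. Theorem 1.1 proves this for all $T>1$. To our knowledge, (ii) is new for $\beta\ne1$ even on the complete graph.

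We do not treat tori of fixed dimension, the original setting of [8]; see Elboim and Sly [6] for infinite cycles in dimension five and higher. Nor do we compute $m$ when $\beta\ne1$.

**Split–merge dynamics.** One motivation of [3] was the construction of dynamics with invariant measure $\mathcal D_{\beta\sigma}$. The diffusion later built in [4] keeps the masses of the atoms frozen, so its invariant measures do not determine their law. A natural dynamics for the masses is the *split–merge process*. Each pair of parts merges at rate $2p_ip_j$, and each part splits at a uniform point at rate $\beta p_i^2$. It leaves $\mathrm{PD}(\beta)$ invariant [13, 16].

**Theorem 1.2** (see §4). *Let $\beta>0$. For every initial partition of total mass one, the time-averaged laws $\frac1t\int_0^t\mathrm{Law}(p(s))\,ds$ converge to $\mathrm{PD}(\beta)$. Hence $\mathrm{PD}(\beta)$ is the only invariant law on partitions of mass one.*

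For $\beta=1$, uniqueness was conjectured by Vershik and proved by Diaconis, Mayer-Wolf, Zeitouni and Zerner [5]. Schramm's coupling covers $\beta\le1$, see [8, 18]. For $\beta>1$ we know only of uniqueness under an analyticity assumption [13].

**The method.** Both theorems reduce to a detailed balance identity, which we solve by means of (1.1). That links should split and merge long cycles in a mean-field way is the heuristic of [8]. To prove it, we adapt Hopf's argument [10] from ergodic theory. Along any permutation, forward and backward averages nearly agree at most points. Inserting a few links joins the past of one vertex to the future of another, and we can do so without making the junction atypical. The averages at the two vertices must therefore agree. Theorem 1.2 rests instead on an entropy production estimate in the spirit of Holley [9].

**Plan of the work.** In §2 we characterize $\mathrm{PD}(\beta)$ by detailed balance and define the local modifications we use. Theorems 1.1 and 1.2 are proved in §3 and §4. The Appendix contains the only part of the proof that uses the expansion of the graphs.

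## 2. Definitions and preliminaries

**Notation.** "W.h.p." means with probability tending to one as $n\to\infty$. Constants $C$ do not depend on $n$. For a kernel $w$ on $V$ we write $w(x,A)$ and $w(A\times B)$ for its sums over the sets indicated. For a permutation $\pi$ we set
$$\vec d(z,z'):=\min\{i\ge0:\pi^iz=z'\}\in[0,\infty],\qquad \operatorname{dist}(z,z'):=\vec d(z,z')\wedge\vec d(z',z).$$
An *arc* is a set of consecutive points of a cycle.

### 2.1 Detailed balance

For $p\in\nabla$, let $p^{(i)}$ and $p^{(ij)}$ denote $p$ with the indicated parts removed. For $F$ on $(0,1]^2\times\nabla$ set
$$\mathsf MF(p):=\sum_{i\ne j}p_ip_j\,F(p_i,p_j,p^{(ij)}),\qquad \mathsf SF(p):=\sum_ip_i\int_0^{p_i}F(a,p_i-a,p^{(i)})\,da.$$
Both are continuous on $\nabla$ if $F\in\mathcal C_c$.

**Proposition 2.1.** *Let $p$ be random in $\nabla$, with total mass $m$. Assume that*
$$\mathbb E\,\mathsf MF(p)=\beta\,\mathbb E\,\mathsf SF(p)\qquad\text{for all }F\in\mathcal C_c.\tag{2.1}$$
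*Then, conditionally on $m>0$, $p/m$ has law $\mathrm{PD}(\beta)$ and is independent of $m$.*

*Proof.* Identity (2.1) equates two finite measures, so it extends to measurable $F\ge0$. Fix a bounded $\varphi\ge0$ with $\varphi(0)=0$, and put
$$e(r_1,\dots,r_k):=\mathbb E\Big[\varphi(m)\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_j(p_{i_j}/m)^{r_j}\Big].$$
The mass $m$ is a function of the arguments of $F$. Thus (2.1) gives
$$e(r_1,r_2,r_3,\dots)=\beta\,\mathrm B(r_1,r_2)\,e(r_1+r_2,r_3,\dots).$$
Iterating, $e(r_1,\dots,r_k)=c_r\,\beta^k\prod_j(r_j-1)!$, where $c_r$ depends only on $r=\sum_j r_j$.

Let $\sigma$ be uniform on $[0,1]$ and $\xi:=\sum_i(p_i/m)\delta_{Y_i}$. Expand $(\xi f)^r$ over set partitions. A block of size $r_j$ carries $(r_j-1)!$ cyclic orders, so
$$\mathbb E[\varphi(m)(\xi f)^r]=c_r\,r!\,Z_r(\beta\sigma f,\dots,\beta\sigma f^r).$$
The choice $f=1$ gives $c_r=\mathbb E\varphi(m)/\langle\beta\rangle_r$. By (1.1), the conditional law of $\xi$ given $m$ is $\mathcal D_{\beta\sigma}$. It remains to rank the atoms. ∎

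### 2.2 Switches and contact kernels

Adding one link changes $\ell$ by $\pm1$, so the Papangelou intensity of $\mathbb P$ lies between $\bar\beta^{-1}/D$ and $\bar\beta/D$. By [7] there is a coupling
$$\omega^-\subseteq\omega\subseteq\omega^+,\qquad\omega^\pm\text{ Poisson of rate }\bar\beta^{\pm1}/D.\tag{2.2}$$
By passing to subsequences, we assume throughout that either $D$ is constant or $D\to\infty$.

Fix $\tau<T\wedge1$. A link is *late* if its time exceeds $T-\tau$. A vertex is *late* if it meets a late link, and *isolated* if it meets no link. By (2.2), w.h.p. at most $2\bar\beta\tau n$ vertices are late.

**Definition 2.2** (Switches). A *switch* $g$ of length $j\ge1$, with ordered *ends* $(x,y)$, is a set of late links on a self-avoiding path from $x$ to $y$ with edges $e_1,\dots,e_j$, of the following form.

- *If $D$ is constant*, fix for each unordered pair of vertices a shortest path, with its edges numbered consecutively. The links lie, in chronological order, on $e_1,\dots,e_{j-1},e_j,e_{j-1},\dots,e_1$. The switch is *available* in $\omega$ if no vertex of the path is late. Set $\iota(g):=0$.
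- *If $D\to\infty$*, the path is arbitrary and each edge carries one link. The switch is *available* if the interior vertices are isolated and the ends are neither isolated nor late. Set $\iota(g):=j-1$.

A switch is *present* in $\omega$ if $g\subseteq\omega$ and $g$ is available in $\omega\setminus g$.

Present switches are connected components of the graph of late links. Up to the order of their ends, they are therefore vertex-disjoint.

In the first case the transpositions of $g$ multiply to $(x\,y)$. In the second they multiply to a single cycle on the path, whose interior vertices are fixed by $\pi_\omega$. In both cases, for available $g$,

> $\pi_{\omega\cup g}$ is $(x\,y)\pi_\omega$, with $\iota(g)$ former fixed points inserted immediately before $x$ and $y$.

Thus the past of $x$ is joined to the future of $y$, and conversely. The number of cycles changes by $1-\iota(g)$ if $C_x=C_y$, and by $-1-\iota(g)$ otherwise.

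Let $\lambda$ be the measure on switches given by the product of the intensities $dt/D$ of their links. The multivariate Mecke formula [12, Ch. 4] gives, for $F\ge0$,
$$\mathbb E\sum_{g\text{ present}}F(\omega,g)=\mathbb E\int_{g\text{ available}}\beta^{\ell(\omega\cup g)-\ell(\omega)}F(\omega\cup g,g)\,\lambda(dg).\tag{2.3}$$

**Definition 2.3** (Contact kernels). Fix $\tau$ and $k$, and consider switches of length at most $k$ with ends $(x,y)$. Let $v(x,y)$ be the indicator that one is present. Let $u(x,y)$ be the integral of $\beta^{-\iota(g)}\lambda(dg)$ over the available ones. The *contact kernel* is $\kappa:=(u+v)/C$, with the constant $C$ chosen so that all row sums are at most one.

The kernel $\kappa$ is symmetric. A new link only affects switches through its two vertices. Hence, for every finite set of links $g$,
$$\sum_{z,z'}|\kappa_{\omega\cup g}(z,z')-\kappa_\omega(z,z')|\le C\,\#g.\tag{2.4}$$
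We write
$$N(a,b):=\frac1n\sum_{z,z'}\kappa(z,z')\,\mathbf 1\{a<\operatorname{dist}(z,z')\le b\}.$$

## 3. Proof of Theorem 1.1 and accessory results

### 3.1 Finite-dimensional statements

Let $\psi$ map $V$ to the unit ball of a Euclidean space. Define
$$\Psi_h^+(z):=\frac1h\sum_{i=0}^{h-1}\psi(\pi^iz),\qquad\Psi_h^-(z):=\Psi_h^+(\pi^{-h}z),\qquad\Delta_h:=|\Psi_h^+-\Psi_h^-|.$$
Given integers $h_0,R\ge1$, let $\operatorname{Av}_h$ denote the average over $h\in\{h_0,2h_0,\dots,2^{R-1}h_0\}$.

**Lemma 3.1.** *For every permutation, $\operatorname{Av}_h\frac1n\sum_z\Delta_h(z)^2\le4/R$.*

*Proof.* We have $\frac12(\Psi_h^++\Psi_h^-)=\Psi_{2h}^+\circ\pi^{-h}$. The parallelogram law gives $\|\Delta_h\|_2^2=4\|\Psi_h^+\|_2^2-4\|\Psi_{2h}^+\|_2^2$. The sum over $h$ telescopes. ∎

We need this estimate at the junction created by a new switch.

**Definition 3.2** (Probes). A *probe* is a random measure $\mathfrak m$ on the switches available in $\omega$, given for each $n$ and with $\tau$ fixed, such that
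$$w(x,y):=\mathfrak m\{g\text{ has ends }(x,y)\}$$
is symmetric with row sums at most one. We use the following terms.

1. The probe is *bounded* if its switches have bounded length and $\mathfrak m\le C\lambda$.
2. It has *scale* $h_n$ if its switches have length at most $Ch_n$ and, for all $h_0\ge h_n$ and $R\ge1$,
$$\operatorname{Av}_h\ \frac1n\,\mathbb E\int\Delta'_h(y)\,\mathbf 1\{|C'_y|>2h_n\}\,\mathfrak m(dg)\le\frac C{\sqrt R}.\tag{3.1}$$
Here and below, primed objects are computed in $\omega\cup g$. The bound is required uniformly for all $\psi$ that are functions of the configuration and of independent auxiliary randomness.
3. It is *$(\Lambda,\varepsilon)$-spread* if w.h.p. every partition of $V$ into cells $A$ of size at most $\Lambda$ satisfies $\sum_x\max_Aw(x,A)\le\varepsilon n$.
4. It is *$(t,c)$-connecting* if w.h.p. $w(S\times S')\ge cn$ for all sets $S,S'$ of at least $tn$ non-isolated vertices. It is *$(t,c)$-self-connecting* if this holds for $S=S'$.

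A bounded probe has scale $1$. Indeed, by (2.3) and the disjointness of present switches, the left-hand side of (3.1) is at most $C\operatorname{Av}_h\frac1n\mathbb E\sum_y\Delta_h(y)$, and Lemma 3.1 applies.

The next statement is proved in the Appendix.

**Proposition 3.3.** *Let $t\in(0,1)$.*

*(a) On expanders, for every $\varepsilon>0$ there is a bounded probe which is $(t,t^2/16)$-connecting and $(\delta n,\varepsilon)$-spread for some $\delta>0$.*

*(b) On hypercubes, for every $\alpha>0$ there are $c>0$ and a $(t,c)$-connecting probe of scale $\lfloor n^\alpha\rfloor$. For every $\varepsilon>0$, it is $(\delta n,\varepsilon)$-spread for some $\delta>0$.*

*(c) On hypercubes, there is a bounded $(t,t^2/16)$-self-connecting probe. For every $\varepsilon>0$, it is $(n^\alpha,\varepsilon)$-spread for some $\alpha>0$.*

Given a $(\Lambda,\varepsilon)$-spread probe, cut each cycle longer than $\Lambda$ into arcs of length between $\Lambda/2$ and $\Lambda$, and leave the other cycles whole. Let $A(y)$ be the resulting cell of $y$. Call $(x,y)$ *separated* if $x\notin A(y)$ and $A(y)$ contains every $z$ with $\operatorname{dist}(y,z)\le3\varepsilon\Lambda$. There are at most $2n/\Lambda$ cuts, so the second condition fails for at most $12\varepsilon n$ vertices $y$. Hence, w.h.p.,
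$$w\{(x,y)\text{ not separated}\}\le13\varepsilon n.\tag{3.2}$$
Separated pairs satisfy $\operatorname{dist}(x,y)>3\varepsilon\Lambda$.

**Lemma 3.4.** *Suppose that some probe of scale $h_n$ is $(t,c)$-self-connecting and $(\Lambda,\varepsilon)$-spread, where $\Lambda=\Lambda_n\to\infty$ and $\varepsilon\le tc/100$. Then every contact kernel satisfies*
$$\lim_{R\to\infty}\limsup_n\ \mathbb P\big(N(2^Rh_n,\varepsilon\Lambda)\ge4t\big)=0.$$

*Proof.* Take $h_0:=h_n$ and $L:=2^Rh_n$. We may assume $L<\varepsilon\Lambda$. Define
$$\psi(z):=\sum_{z'}\kappa(z,z')\,\mathbf 1\big\{L<\vec d(z,z')\le\varepsilon\Lambda\wedge\tfrac12|C_z|\big\}.$$
Suppose $N(L,\varepsilon\Lambda)\ge4t$. By symmetry of $\kappa$, the mean of $\psi$ is at least $2t$. So for each $h$ the set $Y:=\{\Psi_h^+\ge t\}$ has at least $tn$ points, all in cycles longer than $2L$.

Consider the separated pairs $(x,y)\in Y^2$ with $|C_x|\le|C_y|$. By symmetry of $w$ and (3.2), their $w$-mass is w.h.p. at least $(c/2-13\varepsilon)n$. Add a switch with such ends. We estimate the two averages at $y$.

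*Forward average.* The orbit segments that contribute to $\Psi_h^+(y)$ end fewer than $2\varepsilon\Lambda\wedge|C_y|$ steps after $y$. They neither meet $x$ nor return to $y$, so they are unchanged. Also $|C'_y|\ge|C_y|\wedge3\varepsilon\Lambda$, so the upper cutoff in $\psi$ does not decrease. By (2.4),
$$\Psi_h'^+(y)\ge t-Ch_n/h.$$

*Backward average.* Apart from inserted vertices, the $h$ new predecessors of $y$ are the old predecessors of $x$. Let $z$ be the $i$-th new predecessor, with $\iota(g)<i\le h$, and let $z'$ contribute to $\psi'(z)$. Then $z'$ lies $s$ steps after $y$, where
$$0<s\le(\varepsilon\Lambda\wedge\tfrac12|C'_y|)-i.$$
Since $|C'_y|\le2|C_y|+\iota(g)$, we get $s<\varepsilon\Lambda\wedge|C_y|$. Hence $z'\in A(y)$. Writing $\phi_A(x):=\frac1h\sum_{i=1}^h\kappa(\pi^{-i}x,A)$, we obtain
$$\Psi_h'^-(y)\le\phi_{A(y)}(x)+Ch_n/h.$$

Now $\sum_A\phi_A\le1$, so the spread property gives $\sum_{x,y}w(x,y)\phi_{A(y)}(x)\le\varepsilon n$. The integral in (3.1), divided by $n$, is therefore at least
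$$t(c/2-13\varepsilon)-\varepsilon-Ch_n/h\ \ge\ tc/3-Ch_n/h.$$
Since $\operatorname{Av}_hh_n/h\le2/R$, inequality (3.1) bounds the probability in question by $CR^{-1/2}+o(1)$. ∎

**Corollary 3.5** (No mesoscopic contacts). *Every contact kernel satisfies*
$$\lim_{L\to\infty,\ \delta\to0}\ \limsup_n\ \mathbb E\,N(L,\delta n)=0.$$

*Proof.* Fix $t$. On expanders, apply Lemma 3.4 with the probe of Proposition 3.3(a). On hypercubes, first use (c), which covers the distances from a large constant to $\varepsilon n^\alpha$, for some $\alpha>0$. Then use (b) with exponent $\alpha/2$, which covers those from $2^Rn^{\alpha/2}$ to a fixed fraction of $n$. As $N\le1$, the limit is at most $8t$. ∎

*Proof of Theorem 1.1(i).* Fix $t$ and put $c:=t^2/16$. By Proposition 3.3(a) or (c), there is a bounded $(t,c)$-self-connecting probe which is $(\Lambda,c/100)$-spread with $\Lambda\to\infty$. Let $\kappa$ be the contact kernel with the same $\tau$ and the same maximal length, so that $w\le C\kappa$.

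Let $S:=\{z:L<|C_z|\le\delta n\}$. If $|S|\ge tn$, then by (3.2) the pairs in $S^2$ with $\operatorname{dist}>L$ have $w$-mass at least $cn/2$, w.h.p. Those lying in a common cycle contribute at most $CnN(L,\delta n)$.

For the other pairs, adding the switch merges two cycles. It produces a present switch whose ends are at distance in $(L,2\delta n]$. By (2.3), these pairs contribute at most $Cn\,\mathbb EN(L,2\delta n)$ in expectation. Therefore
$$\mathbb P(|S|\ge tn)\le C\,\mathbb EN(L,2\delta n)+o(1),$$
with $C$ independent of $L$ and $\delta$. Corollary 3.5 completes the proof. ∎

From now on let $U:=\{z:|C_z|>\sqrt n\}$, and set
$$\kappa^*(z,z'):=\kappa(z,z')\,\mathbf 1\{z,z'\in U,\ \operatorname{dist}(z,z')>\sqrt n\},\qquad m_n:=\frac{|U|}n,\qquad a_n:=\frac{\kappa^*(U\times U)}n.$$
Adding a switch of length $O(\sqrt n)$ changes the indicator only for pairs with a point in some set of $O(\sqrt n)$ vertices. So it changes $|U|$, and $\kappa^*$ in $\ell^1$-norm, by $O(\sqrt n)$.

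For the contact kernel chosen in the last proof there is $c'>0$ with
$$\mathbb P(m_n\ge t,\ a_n<c')\to0.\tag{3.3}$$
Indeed, if $m_n\ge t$, the pairs in $U^2$ with $\operatorname{dist}>L$ have $w$-mass at least $cn/2$, w.h.p. Those with $\operatorname{dist}\le\sqrt n$ contribute at most $CnN(L,\sqrt n)$, which is negligible as $L\to\infty$.

**Proposition 3.6** (Equidistribution of contacts). *For every contact kernel, with the supremum taken over arcs $I,I'\subseteq U$,*
$$\sup_{I,I'}\Big|\frac{\kappa^*(I\times I')}n-a_n\frac{|I|\,|I'|}{|U|^2}\Big|\to0\quad\text{in probability.}$$

*Proof.* Fix $t$. Proposition 3.3 provides a $(t,c)$-connecting probe of scale at most $n^{1/3}$, with $c\le1$, which is $(\delta n,\varepsilon)$-spread for $\varepsilon:=ct^2/40$. By Corollary 3.5, choose $\delta'\le\delta\wedge t$ with $\limsup_n\mathbb EN(\sqrt n,\delta'n)\le\varepsilon$.

Mark $K$ independent uniform vertices. Let $A_i$ be the arc from the $i$-th mark up to, but excluding, the next mark on its cycle. By Theorem 1.1(i), we can fix $K$ so that, for large $n$, the following holds with probability at least $1-\varepsilon$: every $A_i$ has at most $\delta'n$ points, and the $A_i$ cover all but $tn$ points of $U$. Put
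$$\psi(z):=(\kappa^*(z,A_i))_{i\le K},\qquad h_0:=\lceil n^{2/3}\rceil,\qquad H:=2^Rh_0.$$
Note that $\|\psi(z)\|_1\le1$.

*Step 1.* We claim that, for $R$ and then $n$ large, some deterministic $h\in[h_0,H]$ satisfies
$$\frac1n\,\mathbb E\sum_{x,y\in U}w(x,y)\,\|\Psi_h^+(x)-\Psi_h^+(y)\|_1\le40\varepsilon.\tag{3.4}$$

Discard the pairs which contain a mark, or contain a point in a cycle of length at most $3H$, or satisfy $\operatorname{dist}(x,y)\le3H$. By Theorem 1.1(i) and (3.2), their expected mass is at most $13\varepsilon n+o(n)$.

Add a switch at a remaining pair. Every $A_i$ containing neither $x$ nor $y$ is unchanged. Since $h\gg\sqrt n$, for such $i$ we have
$$\Psi'^+_{h,i}(y)=\Psi^+_{h,i}(y)+o(1),\qquad\Psi'^-_{h,i}(y)=\Psi^-_{h,i}(x)+o(1).$$
Consequently
$$\|\Psi_h^+(y)-\Psi_h^+(x)\|_1\le\sqrt K\big(\Delta'_h(y)+\Delta_h(x)\big)+\sum_{i:\,A_i\cap\{x,y\}\ne\emptyset}\big(\Psi^+_{h,i}(y)+\Psi^-_{h,i}(x)\big)+o(1).$$

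Integrate against $\mathfrak m/n$ and take expectations. By (3.1) and Lemma 3.1, the first term contributes at most $C\sqrt{K/R}\le\varepsilon$ for some $h$.

For the sum, restrict to the event that all $|A_i|\le\delta'n$. The term $\Psi^+_{h,i}(y)$ with $x\in A_i$, and the term $\Psi^-_{h,i}(x)$ with $y\in A_i$, contribute at most $\varepsilon$ each by the spread property. The term $\Psi^+_{h,i}(y)$ with $y\in A_i$ counts contacts within one cell, unless $y$ is within $h$ steps of a mark. It therefore contributes at most $\mathbb EN(\sqrt n,\delta'n)+o(1)$. The same holds for the remaining term. The discarded pairs and the complementary event contribute at most $28\varepsilon+o(1)$. This proves (3.4).

*Step 2.* By Markov's inequality, with probability at least $1-t$ the sum in (3.4) is at most $ctn$. Assume this, together with the connecting property and the stated properties of the $A_i$.

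Let $B$ be any union of the $A_i$, and let $f\in[0,1]^V$ be the forward $h$-average of $\kappa^*(\cdot,B)$. Then
$$\sum_{x,y\in U}w(x,y)|f(x)-f(y)|\le ctn.$$
Apply the connecting property to the $\lceil tn\rceil$ lowest and the $\lceil tn\rceil$ highest points of $f$ in $U$. It shows that the other values of $f$ on $U$ lie in an interval of length $t$. Hence
$$\sum_{z\in U}\Big|f(z)-\frac{\kappa^*(U\times B)}{|U|}\Big|\le7tn,$$
which is also trivially true if $|U|\le2\lceil tn\rceil$.

Summing over an arc $I\subseteq U$ gives
$$\kappa^*(I\times B)=\frac{|I|}{|U|}\,\kappa^*(U\times B)+O(tn),$$
with an absolute implied constant. Every arc $I'\subseteq U$, and $U$ itself, differs from some such $B$ by at most $3tn$ points. So the same relation holds with $I'$ or $U$ in place of $B$. By the symmetry of $\kappa^*$, these two relations show that the supremum in the statement is $O(t)$. This happens with probability at least $1-2t-o(1)$, and $t$ is arbitrary. ∎

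### 3.2 Infinite-dimensional statements

*Proof of Theorem 1.1(ii).* Fix $t>0$ and a contact kernel satisfying (3.3). Along a further subsequence, $(p^n,m_n,a_n)\to(p,m,a)$ in law. By part (i), $m=\sum_ip_i$. By (3.3), $a>0$ almost surely on $\{m>t\}$.

Let $F\in\mathcal C_c((0,1]^2\times\nabla)$ and $\Phi\in\mathcal C([0,1]^2)$. Let $r\in\nabla$ list the normalized lengths of the cycles containing neither $x$ nor $y$. Define
$$\begin{aligned}
H^{\ne}(x,y)&:=\mathbf 1\{C_x\ne C_y\}\,F\big(|C_x|/n,\ |C_y|/n,\ r\big)\,\Phi(m_n,a_n),\\
H^{=}(x,y)&:=\mathbf 1\{C_x=C_y\}\,F\big(\vec d(x,y)/n,\ \vec d(y,x)/n,\ r\big)\,\Phi(m_n,a_n).
\end{aligned}$$
Adding a switch of bounded length with ends $(x,y)$ exchanges $H^{\ne}(x,y)$ and $H^=(x,y)$, up to a uniform $o(1)$. Thus (2.3) yields
$$\beta\,\mathbb E\sum vH^==\mathbb E\sum uH^{\ne}+o(n),\qquad \beta\,\mathbb E\sum uH^==\mathbb E\sum vH^{\ne}+o(n).$$
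Adding these identities,
$$\beta\,\mathbb E\sum_{x,y}\kappa H^==\mathbb E\sum_{x,y}\kappa H^{\ne}+o(n).$$

Since $F$ has compact support, only boundedly many cycles contribute, and $\kappa=\kappa^*$ on the contributing pairs for large $n$. On those cycles, $H^=$ and $H^{\ne}$ are uniformly approximated by functions constant on products of boundedly many arcs. Proposition 3.6 therefore gives, in the limit,
$$\beta\,\mathbb E\Big[\frac a{m^2}\,\Phi(m,a)\,\mathsf SF(p)\Big]=\mathbb E\Big[\frac a{m^2}\,\Phi(m,a)\,\mathsf MF(p)\Big].$$
For $F\ge0$ this extends to measurable $\Phi\ge0$. Choose $\Phi=m^2a^{-1}\mathbf 1\{m>t,\,a>0\}$. We obtain (2.1) restricted to $\{m>t\}$, a statement about the law of $p$ alone. Let $t\to0$ and apply Proposition 2.1.

For the colors, let $f$ be bounded and continuous, and condition on $\omega$. The cycles shorter than $\delta n$ contribute to the empirical mean of $f$ their total mass times $\sigma f$, with variance at most $\delta\|f\|_\infty^2$. Hence the limit is $\sum_ip_i\delta_{Y_i}+(1-m)\sigma$. ∎

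*Proof of Theorem 1.1(iii).* Regard the links as edges of a multigraph. The cycle $C_z$ is contained in the component of $z$. We claim that, for fixed $L$, all but $o(n)$ vertices $z$ with $|C_z|\le L$ have $C_z$ equal to their component, w.h.p.

Follow the trajectory of $z$ with time made periodic. Summed over $z$, the first $L$ periods contain $2L\,\#\omega$ link crossings. So, outside a set of expected density $O(L/L')$, the trajectory crosses at most $L'$ links in that time. As $D\to\infty$, the ball of radius $L'+1$ around $z$ in $\omega^+$ is w.h.p. a tree.

In a tree, a closed trajectory that leaves a vertex through a link must return through the same link. It then proceeds to the next link at that vertex. It thus crosses every link at every vertex it visits, and covers the whole component. This proves the claim.

The multigraphs $\omega^\pm$ converge locally to Poisson$(\bar\beta^{\pm1}T)$ branching trees. Their numbers of vertices in components of size at most $L$ are concentrated, since one link changes these by at most $2L$. Use (2.2), let $L\to\infty$, and apply part (i). ∎

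## 4. Proof of Theorem 1.2 and accessory results

### 4.1 Finite-dimensional statements

For $m\in(0,1]$, define a $\sigma$-finite measure $\nu_m$ on finite partitions of $m$ by
$$\int F\,d\nu_m:=m\sum_{k\ge1}\frac{\beta^k}{k!}\int_{p_1+\dots+p_k=m}F(p)\,\frac{dp_1\cdots dp_{k-1}}{p_1\cdots p_k}.$$
An *injection* of mass $y$ adds $y$ to a part $p_i$ chosen with probability $p_i/m$.

**Lemma 4.1.** *(a) There is a measure $J_m$ with $\int\mathsf MF\,d\nu_m=\beta\int\mathsf SF\,d\nu_m=\int F\,dJ_m$ for all $F\ge0$.*

*(b) The image of $\nu_m$ under an injection of mass $y$ is at most $\nu_{m+y}$.*

*(c) $\nu_m(\min_ip_i>\epsilon)\le\beta\epsilon^{-\beta}$ for $\epsilon\in(0,1)$.*

*Proof.* (a) On triples $(a,b,r)$ where $r$ has $k$ parts, both measures have density $m\beta^{k+2}/(k!\,r_1\cdots r_k)$.

(b) The density of the image with respect to $\nu_{m+y}$ is $(m+y)^{-1}\sum_ip_i\mathbf 1\{p_i>y\}\le1$.

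(c) Write the prefactor $m$ as $\sum_ip_i$, which cancels one factor in the denominator. The measure is then at most
$$\beta\sum_{k\ge1}\frac{(\beta\log(1/\epsilon))^{k-1}}{(k-1)!}=\beta\epsilon^{-\beta}.\qquad∎$$

**Lemma 4.2.** *Start the split–merge process $q(s)$ from a single part $m_0$. Perform deterministic injections at a locally finite set of times, with total mass $m_s\le1$. Put*
$$I(s):=\sup_{|F|\le1}\big|\mathbb E\,\mathsf MF(q(s))-\beta\,\mathbb E\,\mathsf SF(q(s))\big|.$$
*Then $\int_0^tI(s)^2\,ds\le C\log(2+t)$, where $C$ depends only on $\beta$ and $m_0$.*

*Proof.* The initial state is an atom of $\nu_{m_0}$ of mass $\beta$. By Lemma 4.1(a) and (b), the law of $q(s)$ has a density $f_s\le1/\beta$ with respect to $\nu_{m_s}$. Write $f_s':=f_s(a,b,r)$ and $f_s'':=f_s(a+b,r)$.

Let $\varphi_\epsilon(x):=(x+\epsilon)\log(x+\epsilon)-\epsilon\log\epsilon$. This function is convex, is Lipschitz on $[0,1/\beta]$, vanishes at $0$, and dominates $x\log x$. By Lemma 4.1(b) and Jensen's inequality, injections do not increase $\int\varphi_\epsilon(f_s)\,d\nu_{m_s}$. The jump rates are bounded, so between injections the derivative of this quantity is
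$$-\int(f_s'-f_s'')\,\log\frac{f_s'+\epsilon}{f_s''+\epsilon}\,dJ_{m_s}.$$
Integrate in time and let $\epsilon\to0$. Fatou's lemma gives
$$\int_0^t\!\!\int(f_s'-f_s'')\log\frac{f_s'}{f_s''}\,dJ_{m_s}\,ds\ \le\ \log\frac1\beta-\int f_t\log f_t\,d\nu_{m_t}.\tag{4.1}$$

Put $W:=(\beta+1)\log(1/\min_iq_i)$. Lemma 4.1(c) gives $\int e^{-W}d\nu_{m_t}\le\beta(\beta+1)$. By Jensen's inequality,
$$-\int f_t\log f_t\,d\nu_{m_t}\le\mathbb EW(q(t))+\log(\beta(\beta+1)).$$
Splits create a part smaller than $\epsilon$ at rate at most $2\beta\epsilon$. Hence $\mathbb P(\min_iq_i(t)<\epsilon)\le2\beta\epsilon t$ for $\epsilon<m_0$, and $\mathbb EW(q(t))\le C\log(2+t)$.

Finally, $I(s)\le\int|f_s'-f_s''|\,dJ_{m_s}$ and $\int(f_s'+f_s'')\,dJ_{m_s}\le1+\beta$. The claim follows from (4.1), the Cauchy–Schwarz inequality, and the bound $(x-y)\log(x/y)\ge2(x-y)^2/(x+y)$. ∎

### 4.2 Infinite-dimensional statements

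*Proof of Theorem 1.2.* Call the largest initial part, of mass $m_0$, the *core*, and call the other parts *dust*. Fragments of core parts belong to the core, as does the result of any merger involving a core part. Let $m_s$ be the mass of the core.

A dust part $y$ is absorbed at rate $2ym_s$, whatever the internal state of the core. So the dust evolves autonomously. Conditionally on its history, the core is a process as in Lemma 4.2.

Follow a tagged point of the dust. Its part has positive size at all times, so it undergoes infinitely many transitions. Until absorption, each of these is an absorption with probability at least $2m_0/(2+\beta)$. Hence $\mathbb E(1-m_s)\to0$.

Let $|F|\le1$. The terms of $\mathsf MF-\beta\,\mathsf SF$ that merge or split a dust part sum to at most $(2+\beta)(1-m_s)$ in absolute value. Given the history of the dust, the other terms are controlled by Lemma 4.2. Therefore
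$$\frac1t\int_0^t\mathbb E\big[\mathsf MF(p(s))-\beta\,\mathsf SF(p(s))\big]\,ds\to0.\tag{4.2}$$

Every limit point of the time-averaged laws thus satisfies (2.1). By Proposition 2.1, it is the law of $m$ times an independent $\mathrm{PD}(\beta)$ partition. Under it, $\mathbb E\sum_ip_i^2=\mathbb Em^2/(1+\beta)$.

Now take $F=1$ in (4.2). The integrand is $1-(1+\beta)\,\mathbb E\sum_ip_i(s)^2$, and $\sum_ip_i^2$ is continuous on $\nabla$. Hence $\mathbb Em^2=1$, so $m=1$ almost surely. This proves convergence. Uniqueness follows by integrating over the initial state with respect to an invariant law. ∎

## 5. Appendix

We prove Proposition 3.3. Let $P$ be the transition matrix of simple random walk. Let $\mathcal I$ be the set of vertices isolated in $\omega^+$, which are also isolated in $\omega$. Each vertex belongs to $\mathcal I$ with probability $q:=e^{-\bar\beta T}$. We shall use that, for every kernel $Q\ge0$ and every partition,
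$$\sum_x\max_AQ(x,A)\le\Big(n\sum_A\|Q\mathbf 1_A\|_2^2\Big)^{1/2}.\tag{5.1}$$

**Lemma 5.1.** *Let $D\to\infty$, fix $j$, and put $P_j:=(P\mathbf 1_{\mathcal I}/q)^{j-1}P$. Then $\|P_j-P^j\|_{\infty\to1}=o(n)$ in probability.*

*Proof.* Given $f\in[0,1]^V$, form a set $Z$ by including each $z$ independently with probability $f(z)/\sqrt D$. Both $|Z|$ and $\|\sqrt D\,P\mathbf 1_Z-Pf\|_2^2$ have mean at most $n/\sqrt D$. So for some $Z$ both are at most $3n/\sqrt D$. It follows that $\{Pf:f\in[0,1]^V\}$ has an $o(n)$-net in $\ell^1$ consisting of $e^{o(n)}$ functions with values in $[0,1]$.

For fixed $\phi\in[0,1]^V$, the centered variable $\sum_z\phi(z)(\mathbf 1_{\mathcal I}(z)-q)$ changes by at most $2$ when a link is added to $\omega^+$. The number of links is Poisson with mean $O(n)$. By the bounded differences inequality, the variable exceeds $\epsilon n$ in absolute value with probability exponentially small in $n$. A union bound over products of two functions from the net gives
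$$\sup_{f,f'\in[0,1]^V}\big|\langle Pf,(\mathbf 1_{\mathcal I}/q-1)Pf'\rangle\big|=o(n)\quad\text{in probability}.$$
Now replace the factors $\mathbf 1_{\mathcal I}/q$ in $P_j$ by $1$, one at a time. ∎

*Proof of Proposition 3.3(a).* Let $Q:=\frac1k\sum_{j=1}^kP^j$. On functions of mean zero its norm is at most $r:=2/(k\gamma)$. Choose $k$ so that $r\le\min(\varepsilon/4,t^2/8)$. Then
$$Q(S\times S')\ge|S||S'|/n-rn,\qquad\|Q\mathbf 1_A\|_2^2\le(|A|/n+r^2)|A|.\tag{5.2}$$

Suppose $D$ is constant. For $x\ne y$, if the switches with ends $(x,y)$ are available, spread mass $Q(x,y)$ over them in proportion to $\lambda$. This is a bounded probe with $w\le Q$. By (5.1) and (5.2), it is $(\delta n,\varepsilon)$-spread for small $\delta$. The total mass of $Q-w$ is w.h.p. at most
$$\operatorname{tr}Q+2(D+1)^k\bar\beta\tau n,\qquad\text{where }\operatorname{tr}Q\le1+rn.$$
For small $\tau$, (5.2) gives the connecting property.

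Suppose $D\to\infty$. The kernel $\tilde Q:=\frac1k\sum_{j\le k}P_j$ is a sum of weights of paths with interior in $\mathcal I$. Make the following deletions.

- Delete the paths that are not self-avoiding. Their total weight is $O(n/D)$.
- Delete those with an end at which the row sum of $\tilde Q$ exceeds $2$. By Lemma 5.1, their weight is $o(n)$ in probability.
- Delete those with a late or isolated end.

Halve the remaining weights and choose the late times uniformly. This is a bounded probe. For small $\tau$ at most $tn/4$ vertices are late, w.h.p., so Lemma 5.1 and (5.2) give the connecting property.

For the spread property, group the cells into at most $1+1/\delta$ classes of size at most $2\delta n$. This can only increase $\max_Aw(x,A)$. Lemma 5.1 replaces $\tilde Q$ by $Q$ on these classes at a cost $o(n)$, uniformly in the partition. Conclude by (5.1) and (5.2). ∎

*Proof of Proposition 3.3(c).* Apply the last construction to $P_2$ in place of $\tilde Q$. The matrix $P^2$ is stochastic and positive semidefinite, so $P^2(S\times S)\ge|S|^2/n$. This gives the self-connecting property for small $\tau$.

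We have $w\le P^2/q$, and by convexity $\sum_x\max_AP^2(x,A)\le\sum_x\max_AP(x,A)$. For a cell with $|A|\le n^\alpha$, $\alpha<1$, let $S_A:=\{x:P(x,A)>\sqrt\alpha\}$. Then $s:=|A\cup S_A|\le2|A|/\sqrt\alpha$.

By the edge-isoperimetric inequality, $s$ vertices of the hypercube span at most $\frac s2\log_2s$ edges. Since $D=\log_2n$,
$$P(S_A\times A)\le\frac{s\log_2s}D\le(2\sqrt\alpha+o(1))|A|.$$
Thus $\sum_x\max_Aw(x,A)\le(3\sqrt\alpha+o(1))\,n/q$, and it suffices to take $\alpha$ small. ∎

For part (b) we need switches of length proportional to $D$.

**Lemma 5.2.** *Let $x,y\in\{0,1\}^D$ be at Hamming distance $j$, with $j\to\infty$ and $j\le D/2$. W.h.p., a fraction at least $q^j/2$ of the geodesics from $x$ to $y$ have interior in $\mathcal I$.*

*Proof.* A set $S$ spanning $e(S)$ edges lies in $\mathcal I$ with probability $q^{|S|-e(S)/D}$. So the fraction has mean at least $q^j$.

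Take two independent uniform geodesics. Let $s$ count their common interior vertices, and let $e$ count the adjacent pairs with one vertex in each interior. The second moment of the fraction, divided by its squared mean, is at most $\mathbb Eq^{-s-e/D}$.

Put $\epsilon_j:=\sum_{i=1}^{j-1}\binom ji^{-1}$, which tends to $0$. We have $e\le2j\le D$ and $\mathbb Ee\le2j\epsilon_j$, so $e/D\to0$ boundedly in probability.

For $x_0>0$ let $b_j:=\mathbb E(1+x_0)^s$. Expand over the sets of levels at which the geodesics meet, and single out the first level. This gives
$$b_j=1+x_0\sum_{i=1}^{j-1}\binom ji^{-1}b_{j-i}.$$
Since $\epsilon_j\to0$, the sequence $b_j$ is bounded and tends to $1$. By the Cauchy–Schwarz inequality, $\mathbb Eq^{-s-e/D}\to1$. Conclude by Chebyshev's inequality. ∎

*Proof of Proposition 3.3(b).* Let $Q$ be the kernel that flips each coordinate independently with probability $\varrho\le1/4$, and put $\rho:=1-2\varrho$. Hypercontractivity [15, Ch. 9] and reverse hypercontractivity [14] give
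$$\|Q\mathbf 1_A\|_2^2\le|A|\Big(\frac{|A|}n\Big)^{\frac{1-\rho^2}{1+\rho^2}},\qquad Q(S\times S')\ge s^{1/\varrho}\,n\quad\text{if }|S|,|S'|\ge sn.\tag{5.3}$$
Choose $\tau$ with $\bar\beta\tau\le\min(q^4,t)/4$. Then choose $\varrho$ so small that, for large $n$,
$$2\big(2\bar\beta/(q\tau)\big)^{2\varrho D}\le h_n:=\lfloor n^\alpha\rfloor.$$
In this proof, switches have length in $[\varrho D/2,\,2\varrho D]$.

*Construction.* Let $B$ be the set of vertices that are isolated or interior to a present switch. It contains $\mathcal I$, and adding an available switch does not change it.

Consider a pair $(x,y)$ at Hamming distance $j\in[\varrho D/2,2\varrho D]$ such that a fraction at least $q^j/2$ of its geodesics have interior in $B$. Spread mass $Q(x,y)$ uniformly over these geodesics and over the late times. This defines a measure $f(B,g)\,\lambda(dg)$. Let $\mathfrak m$ be its restriction to available switches.

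Since $Q(x,y)\le\binom Dj^{-1}$ and $j!\binom Dj\ge(D/2)^j$, we have $f\le2(2/(q\tau))^j$. Also $w\le Q$, so (5.1) and (5.3) give the spread property.

*The connecting property.* By Lemma 5.2 and the law of large numbers, the pairs that receive no mass have $Q$-mass $o(n)$, in probability.

Let $B'$ be the set of non-isolated vertices of $B$. By (2.2),
$$\mathbb E|B'|\le n\sum_{j\ge\varrho D/2}j(\bar\beta\tau)^j.$$
By translation invariance, the mass assigned to geodesics through $B'$ is at most $2q^{-2\varrho D}D\,|B'|$. Its mean is $o(n)$ by the choice of $\tau$.

Finally, at most $tn/2$ vertices are late, w.h.p. By (5.3), the probe is $(t,c)$-connecting with $c:=\frac12(t/2)^{1/\varrho}$.

*The scale.* If $y$ is the second end of a present switch $g$ and $|C_y|>2h_n$, set
$$\mu(y):=f(B,g)\,\beta^{\ell(\omega\setminus g)-\ell(\omega)}.$$
Set $\mu(y):=0$ otherwise. Then $\mu\le h_n$. By (2.3) and the invariance of $B$, we have $\mathbb E\sum_y\mu(y)\le n$, and the left-hand side of (3.1) equals $\operatorname{Av}_h\frac1n\mathbb E\sum_y\mu(y)\Delta_h(y)$.

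Let $\bar\mu$ be the forward $h_n$-average of $\mu$. One step of $\pi$ changes $\Delta_h$ by at most $4/h$, so
$$\sum_y\mu\Delta_h\le\sum_y\bar\mu\Delta_h+\frac{4h_n}h\sum_y\mu.$$
By Lemma 3.1 and the Cauchy–Schwarz inequality, it suffices to show that $\mathbb E\sum_y\bar\mu(y)^2\le Cn$. We have
$$\sum_y\bar\mu(y)^2\le\frac1{h_n}\sum_{\operatorname{dist}(y,y')<h_n}\mu(y)\mu(y').$$
The terms where $y$ and $y'$ are ends of the same switch contribute at most $2n$ in expectation.

For two distinct switches $g,g'$, apply (2.3) twice, which removes both. The resulting power of $\beta$ has exponent
$$\ell(\omega\cup g)+\ell(\omega\cup g')-\ell(\omega\cup g\cup g')-\ell(\omega)\in[-2,2].$$
If an end of $g$ and an end of $g'$ are within $h_n$ steps under $\pi_{\omega\cup g\cup g'}$, then some end of $g$ and some end of $g'$ are within $h_n$ steps under $\pi_\omega$. To see this, take two consecutive visits of the orbit segment to ends of different switches.

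The measure $f(B,g)\lambda(dg)$ gives mass at most one to the switches with a prescribed first end, and likewise for the second. So these terms contribute at most $8\bar\beta^2n$ in expectation. This proves (3.1). ∎
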